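\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbf P}}
\def\Gm{{\mathbf G}_m}
\def\Oc{{\mathcal O}}
\def\Ac{{\mathcal A}}
\def\Bc{{\mathcal B}}
\def\Cc{{\mathcal C}}
\def\Sc{{\mathcal S}}
\def\lie{{\mathfrak g}}
\def\dra{\dashrightarrow}
\def\Lt{L_{\mathrm{tor}}}
\def\La{L_{\mathrm{ab}}}
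\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\cov}{cov.gon}
\DeclareMathOperator{\conn}{conn.gon}
\DeclareMathOperator{\mon}{mon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}

\title{The degree of irrationality of abelian covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

For a variety $X$ of dimension $d\ge1$, write $\irr(X)$ for its \textit{degree of irrationality}, the smallest degree that a dominant rational map
$$
X\dra\PP^d
$$
can have. The \textit{covering gonality} and the \textit{connecting gonality} of $X$ are the smallest gonalities of irreducible curves through one, respectively two, general points, so that
$$
\cov(X)\le\conn(X)\le\irr(X).
$$
We study how fast these invariants grow in the unramified abelian covers of a fixed variety. In particular we find the exact order of growth of all three in the homology covers of any smooth variety. All varieties are complex and irreducible.

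Much is known about the gonality of covers of a curve. The inequality of Li and Yau (\cite{LY}) bounds it from below in terms of the first eigenvalue of the Laplacian. Abramovich (\cite{Abr}) applied this to modular curves, and Ellenberg, Hall, and Kowalski (\cite{EHK}) applied it to expanding families of covers. The same inequality shows that the mod $n$ homology cover of a compact curve of genus $g\ge1$ has gonality of order $n^{2g-2}$. In higher dimensions the usual tool is the positivity of the canonical bundle (\cite{BDELU}, and the survey \cite{CM}). Di Cerbo and Lombardi (\cite{DL}) proved that big line bundles on a variety of maximal Albanese dimension acquire arbitrarily large moving Seshadri constants in abelian covers. However, pulling back by multiplication by $n$ scales a divisor class only by $n^2$, and a bound of order $n^2$ is usually far from the truth. Multiplicative bounds are known for complete intersection curves, by Lazarsfeld (\cite{Laz}), and for general complete intersections, by Chen, Church, and Zhao (\cite{CCZ}). To our knowledge the order of growth in homology covers has been open for varieties of dimension at least two.

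Let $U$ be a smooth quasi-projective variety of positive dimension. Put $H=H_1(U,\ZZ)/\text{torsion}$, let $b_1$ be its rank, and let
$$
U_n\to U
$$
be the unramified cover with group $H/nH$. Let $a$ be the dimension of the image of the quasi-Albanese map of $U$, and let $a_0$ be the Albanese dimension of a smooth compactification. The symbol $\asymp$ means that the ratio of the two sides lies between positive constants which do not depend on the cover.

\begin{thmA}
For every such $U$,
$$
\irr(U_n)\asymp\conn(U_n)\asymp n^{\,b_1-a-a_0}.
$$
In particular, if $U$ is projective with irregularity $q$ and Albanese dimension $a$, then $\irr(U_n)\asymp n^{2(q-a)}$.
\end{thmA}

The covering gonality can be smaller, because it detects fibrations. Let $G$ be a semiabelian variety and $X\subset G$ a closed subvariety of positive dimension. By a \textit{subgroup} we always mean a connected algebraic subgroup. For a subgroup $B\subset G$, let $T_B$ be its maximal torus and $X/B$ the closure of the image of $X$ in $G/B$. Define
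\begin{align*}
e(X,B)&=b_1(B)-(\dim X-\dim X/B)-(\dim X/T_B-\dim X/B),\\
e(X)&=\min\{e(X,B)\mid \dim X/B<\dim X\}.
\end{align*}

\begin{thmB}
If $X_n$ is an irreducible component of $[n]^{-1}(X)\subset G$, then
$$
\cov(X_n)\asymp n^{e(X)}.
$$
\end{thmB}

This also gives the order of $\cov(U_n)$ for every $U$ (Remark \ref{covU}). When $G$ is an abelian variety, $e(X,B)$ is twice the codimension of a general fiber of $X\to X/B$ in its coset of $B$. In that case $e(X)>0$ exactly when $X$ has finite stabilizer, that is, when $X$ is of general type (\cite{Ueno}).

We also obtain bounds for arbitrary abelian covers, cyclic ones included. For an isogeny $\pi\colon A'\to A$ of abelian varieties, set
$$
\lambda(\pi)=\min_{B'}\ \deg(\pi|_{B'})^{1/(2\dim B')},
$$
where $B'$ runs over the nonzero abelian subvarieties of $A'$. Thus $\lambda([n])=n$.

\begin{thmC}\leavevmode
\begin{enumerate}
\item Let $X$ be a subvariety of positive dimension of an abelian variety $A$. There is $\kappa>0$ such that
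$$
\cov(X')\ge\kappa\,\lambda(\pi)^{e(X)}
$$
for every isogeny $\pi\colon A'\to A$ and every component $X'$ of $\pi^{-1}(X)$.
\item Let $Y$ be a smooth projective $d$-fold of maximal Albanese dimension whose Albanese variety is simple of dimension $q$. There is $\kappa>0$ such that every connected abelian \'etale cover $Y'\to Y$ of degree $\delta$ satisfies
$$
\cov(Y')\ge\kappa\,\delta^{1-d/q}.
$$
The exponent is optimal for every such $Y$.
\end{enumerate}
\end{thmC}

For subvarieties of tori we get the exact order in every cover. If $X'$ is a $d$-dimensional subvariety of a torus $T'$, let $\mon(X')$ be the least degree of a dominant map $X'\to\Gm^d$ given by $d$ characters of $T'$.

\begin{thmD}
Let $X$ be a subvariety of positive dimension of a torus $T$, contained in no coset of a proper subtorus. As $\pi\colon T'\to T$ runs over all isogenies and $X'$ over the components of $\pi^{-1}(X)$,
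$$
\irr(X')\asymp\conn(X')\asymp\mon(X').
$$
\end{thmD}

The four lower bounds have a common source. The fibers of a pencil of small degree on a curve impose few conditions on the sections of an ambient line bundle, even if we ask for vanishing to high order. As a result, the product of the Harder--Narasimhan slopes of a suitable normal bundle must be small. Informally, the fibers are cut out to first order by equations of low degree.

Against this, we show that the equations of a cover of $X$ have high degree along any curve which moves in a covering family. The only exceptions are equations pulled back from one of finitely many quotients $G/B$ in which the curve is short. Each remaining equation contributes a large slope, and the contributions multiply.

Counting sections along a subvariety by means of the symmetric powers of its conormal bundle is a method of Hartshorne (\cite{Har}), familiar also from the work of Bost (\cite{Bost}). Paoletti (\cite{Pao}) bounded the gonality of space curves in terms of their normal bundles and Seshadri constants by a different argument. The finite list of quotients in Proposition \ref{conormal} is modeled on the structure theorems and height bounds of \cite{BMZ,Hab}, and it is related to Weissauer's study of degenerate Gauss maps (\cite{Wei}).

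\section{Background}

Here we fix notation for families of curves, vector bundles, and semiabelian varieties. The section closes with the count of sections on which our lower bounds rest. The letter $C$ always denotes a smooth connected projective curve.

\begin{definition}
A \textit{covering family of degree $k$} on a variety $X$ consists of
\begin{enumerate}
\item a smooth projective family $\Cc\to S$ of connected curves over a smooth variety,
\item a dominant rational map $x\colon\Cc\dra X$ which is nonconstant on the general fiber, and
\item a morphism $t\colon\Cc\to\PP^1$ of degree $k$ on each fiber.
\end{enumerate}
The family is \textit{connecting} if $\Cc\times_S\Cc\dra X\times X$ is dominant.
\end{definition}

Pencils of minimal degree can be chosen in a family after a base change, and gonality does not increase when we pass from a curve to its image. Hence $\cov(X)$ and $\conn(X)$ are the least degrees of a covering and of a connecting family.

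\begin{remark}\label{basic}
Let $Y\dra X$ be dominant, with $\dim X>0$. Then $\conn(X)\le\conn(Y)$. If the map is generically finite of degree $\delta$, then also
$$
\cov(X)\le\cov(Y)\le\delta\cov(X)\quad\text{and}\quad\irr(Y)\le\delta\irr(X).
$$
\end{remark}

The \textit{slopes} of a vector bundle $N$ of rank $D$ on $C$ are the slopes $\mu_1,\dots,\mu_D$ of the graded pieces of its Harder--Narasimhan filtration, each repeated according to its rank. The bundle is nef exactly when all $\mu_i\ge0$, or equivalently when all its quotients have nonnegative degree. Tensor products and symmetric powers of semistable bundles are semistable (\cite[\S6.4]{PAG}). So for a line bundle $L$, the slopes of $L\otimes\Sym^iN^\vee$ are the numbers
$$
\deg L-\langle\alpha,\mu\rangle,\qquad\alpha\in\NN^D,\ |\alpha|=i,
$$
where $\NN=\{0,1,\dots\}$ and $\langle\alpha,\mu\rangle=\sum\alpha_j\mu_j$. A semistable bundle of rank $r$ and slope $\mu$ has no sections if $\mu<0$. If $\mu\ge0$, twisting down by $\lfloor\mu\rfloor+1$ points shows that $h^0\le r(\mu+1)$.

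The \textit{degree} of a rational map from $C$ to a projective space is the degree of the pullback of $\Oc(1)$ under its extension to $C$. We will need the following standard comparison.

\begin{lemma}\label{height}
Let $Z$ be a quasi-projective variety and let $\alpha,\beta$ be morphisms from $Z$ to projective spaces. Suppose that $\beta$ takes finitely many values on each fiber of $\alpha$. Then there is a constant $K$ such that
$$
\deg(\beta\circ z)\le K\deg(\alpha\circ z)
$$
for every curve $C$ and every rational map $z\colon C\dra Z$.
\end{lemma}

\begin{proof}
Let $Y$ be the closure of the image of $(\alpha,\beta)$. The first projection is generically finite on $Y$, so $\Oc_Y(1,0)$ is big. By Kodaira's lemma, $\Oc_Y(K,-1)$ has a nonzero section for some $K$. This gives the inequality unless $z$ maps into the zero set of the section, which is a proper closed subset of $Z$. Apply induction on the dimension to its components.
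\end{proof}

Now let $G$ be a semiabelian variety of dimension $g$:
$$
0\to T\to G\to A\to0.
$$
Multiplication by $n$ has degree $n^{b_1(G)}$, and $b_1(G)=2g-\dim T$. There are only countably many subgroups of $G$. We identify every tangent space of $G$ with the Lie algebra $\lie$, and write $V=\lie^\vee$ for the space of invariant one-forms. For a subgroup $B$, let $B^\perp\subset V$ be the space of forms vanishing on $B$. Writing $B\wedge B'$ for the identity component of $B\cap B'$, we have $T_B=T\wedge B$ and
$$
(B\wedge B')^\perp=B^\perp+B'^\perp,\qquad(B+B')^\perp=B^\perp\cap B'^\perp.
$$

Let $\overline G$ be Serre's compactification (\cite{Serre}), a $(\PP^1)^{\dim T}$-bundle over $A$. The action of $G$ extends to $\overline G$, so the invariant vector fields do as well, and $[n]$ extends to a finite endomorphism. There is a very ample class
$$
L=\Lt+\La,\qquad[n]^*\Lt=n\Lt,\qquad[n]^*\La=n^2\La,
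$$
where $\Lt$ is a positive multiple of the boundary and $\La$ is the pullback of a symmetric very ample class on $A$. Both summands are nef; for $\Lt$ this holds because opposite boundary components are disjoint and numerically equivalent. We call the embedding given by $L$ a \textit{standard embedding}.

Fix a standard embedding of each quotient $G/B$. For a rational map $x\colon C\dra G$, let $h_B(x)$ be the degree of the resulting map from $C$ to projective space. It is zero exactly when the image of $x$ lies in a coset of $B$.

\begin{lemma}\label{hB}\leavevmode
\begin{enumerate}
\item We have $h_B(nx)\ge n\,h_B(x)$. If the image of $C$ in $G/B$ lies in a translate of an abelian subvariety, then $h_B(nx)=n^2h_B(x)$.
\item For subgroups $B,B'$ there is a constant $K$ such that $h_{B\wedge B'}\le K(h_B+h_{B'})$ and $h_{B+B'}\le Kh_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the formulas for $[n]^*$, since a complete subvariety of $G/B$ misses the boundary. Part (2) is Lemma \ref{height} with $Z=G$.
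\end{proof}

Finally, let $M$ be a smooth projective variety of dimension $D$, let $f\colon C\to M$ be a morphism, and let $t\colon C\to\PP^1$ have degree $k\ge1$. The \textit{normal bundle} of $(f,t)$ is
$$
N=\operatorname{coker}\big(T_C\to f^*T_M\oplus t^*T_{\PP^1}\big)/\text{torsion}.
$$
It has rank $D$, and we denote its slopes by $\mu_1,\dots,\mu_D$. The map $f^*T_M\to N$ is generically an isomorphism. Hence $N$ is nef whenever $f^*T_M$ is.

\begin{theorem}\label{count}
Assume that $f^*T_M$ is nef. Let $L$ be a line bundle on $M$ with $h=\deg f^*L\ge1$, let $\Sigma\subset H^0(M,L)$ be a subspace, and let $j\in\NN\cup\{\infty\}$. Suppose that for all but finitely many $p\in C$, no nonzero element of $\Sigma$ vanishes to order $>j$ at $f(p)$. Then
$$
\dim\Sigma\le3k\cdot\#\{\alpha\in\NN^D\mid|\alpha|\le j,\ \langle\alpha,\mu\rangle\le2h\}.
$$
\end{theorem}

\begin{proof}
Put $m=\lfloor h/k\rfloor$, and consider the space $\Sigma'=\Sigma\otimes H^0(\PP^1,\Oc(m))$ of sections of $L\boxtimes\Oc(m)$ on $M\times\PP^1$. The pullback $L'$ of this line bundle to $C$ has degree $h+mk\le2h$, and
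$$
\dim\Sigma'\ge(h/k)\dim\Sigma.
$$
Let $\Gamma\subset M\times\PP^1$ be the image of $C$. Let $\Sigma'_i\subset\Sigma'$ consist of the sections which vanish to order $\ge i$ at the general point of $\Gamma$, and hence at every point of $\Gamma$. Then $\Sigma'_i=0$ for large $i$. If $j$ is finite then already $\Sigma'_{j+1}=0$: by hypothesis, a section in this space restricts to zero on $M\times\{t(p)\}$ for all but finitely many $p$.

The $i$-jet of a section in $\Sigma'_i$ pulls back to a section of $L'\otimes\Sym^i(f,t)^*\Omega_{M\times\PP^1}$. Near a general point of $\Gamma$, the original section lies in the $i$th power of the ideal of $\Gamma$. So the jet lies generically, and therefore everywhere, in the subbundle $L'\otimes\Sym^iN^\vee$. We obtain an injection
$$
\Sigma'_i/\Sigma'_{i+1}\hookrightarrow H^0(C,L'\otimes\Sym^iN^\vee).
$$
As $N$ is nef, all slopes of the bundle on the right are at most $2h$. Its space of sections thus has dimension at most $2h+1\le3h$ times the number of $\alpha$ with $|\alpha|=i$ and $\langle\alpha,\mu\rangle\le2h$. Summing over $i\le j$ proves the theorem.
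\end{proof}

\begin{corollary}\label{product}
Let $M=\PP^{r_1}\times\dots\times\PP^{r_l}$, with all $r_j\ge1$, and suppose the components of $f$ have degrees $h_1,\dots,h_l\ge1$. Then
$$
k\ge\frac1{3\,D!\,(2D)^D}\cdot\frac{\mu_1\cdots\mu_D}{h_1^{r_1}\cdots h_l^{r_l}}.
$$
\end{corollary}

\begin{proof}
By the Euler sequence, the pullback of $T_{\PP^{r_j}}$ has all slopes $\ge h_j$. In particular every $\mu_i$ is positive. For large $R$ apply Theorem \ref{count}, with no bound on the order of vanishing, to all sections of $L=\Oc(\lfloor R/h_1\rfloor,\dots,\lfloor R/h_l\rfloor)$. Since $h\le DR$, this gives
$$
\frac{R^D}{D!\,\prod h_j^{r_j}}\le h^0(L)\le3k\prod_{i=1}^D\Big(1+\frac{2DR}{\mu_i}\Big).
$$
Divide by $R^D$ and let $R\to\infty$.
\end{proof}

\section{Normal bundles of covering curves}

Fix a closed subvariety $X\subset G$ of positive dimension. From now on $K$ and $\kappa$ denote positive constants which depend only on $X$, $G$, and the chosen standard embeddings; their values may change from one use to the next. Our task in this section is to produce large slopes in the normal bundle of a curve which moves in a cover of $X$.

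Let $y\colon C\dra X$ be a rational map whose image meets the smooth locus $X_{\mathrm{sm}}$. Call a subbundle of $V\otimes\Oc_C$ \textit{conormal} if its fiber at a general point $p$ annihilates $T_{y(p)}X$.

\begin{proposition}\label{conormal}
There are a finite set $\Bc$ of subgroups of $G$, containing $0$ and $G$, and a constant $K$, with the following property. For every $y$ as above, one can attach to each real $u>0$ a group $B(u)\in\Bc$ so that
\begin{enumerate}
\item $B(u')\subset B(u)$ for $u'\ge u$, and $B(u)=0$ for large $u$;
\item $h_{B(u)}(y)\le Ku$;
\item every conormal subbundle of degree $\ge-u$ is contained in $B(u)^\perp\otimes\Oc_C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\PP(V)$ be the space of lines in $V$, and consider the conormal variety
$$
\Lambda=\{(z,[\omega])\in X_{\mathrm{sm}}\times\PP(V)\mid\omega(T_zX)=0\}.
$$
Let $Z\subset\Lambda$ be irreducible and locally closed, and let $B$ be the largest subgroup on which all the forms $\omega$ occurring in $Z$ vanish. Take $[\omega]$ very general in the image of $Z$. By countability, every subgroup on which $\omega$ vanishes lies in $B$.

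Let $F\subset X_{\mathrm{sm}}$ be a component of the fiber of $Z$ over $[\omega]$. The tangent spaces of $F$ at smooth points are annihilated by $\omega$, and they span the Lie algebra of the subgroup generated by $F-F$. So $F$ lies in a coset of $B$. Thus the image of $Z$ in $G/B\times\PP(V)$ is generically finite over its image in $\PP(V)$.

By Noetherian induction, $\Lambda$ is therefore a finite union of locally closed subvarieties $Z_i$, equipped with subgroups $B_i$, such that $\omega\in B_i^\perp$ on $Z_i$ and the map $Z_i\to G/B_i$ takes finitely many values on each fiber of $Z_i\to\PP(V)$. Let $K_0>0$ be a constant given by Lemma \ref{height} for all of these pairs of maps. Add the zero subgroup to the list of the $B_i$, and define
$$
B(u)=\bigwedge\{B_i\mid h_{B_i}(y)\le K_0u\},
$$
the empty intersection being $G$. Let $\Bc$ be the set of all groups $\bigwedge_{i\in I}B_i$. Then (1) is clear, and (2) follows from Lemma \ref{hB}(2).

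A conormal line subbundle of degree $\ge-u$ defines a rational map $C\dra\Lambda$ whose projection to $\PP(V)$ has degree $\le u$. The generic point of $C$ maps into some $Z_i$. Then $h_{B_i}(y)\le K_0u$, and the line bundle lies in $B_i^\perp\otimes\Oc_C\subset B(u)^\perp\otimes\Oc_C$.

Now let $R$ be a conormal subbundle of rank $r\ge1$ and degree $\ge-u$. Contraction with elements of $\bigwedge^{r-1}\lie$ gives maps $\det R\to R$ whose images span $R$. The saturation of each nonzero image is a conormal line subbundle of degree $\ge-u$. This proves (3).
\end{proof}

We now set up the situation of the main theorems. Let $\pi\colon G'\to G$ be an isogeny, which we use to identify the Lie algebras, and let $X'$ be a component of $\pi^{-1}(X)$. Suppose we are given a covering family of degree $k$ on $X'$. Let
$$
x\colon C\dra X',\qquad t\colon C\to\PP^1
$$
be a very general member. Put $y=\pi\circ x$, and let $B(u)$ be the groups attached to $y$. For general $p\in C$, write
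$$
\tau=T_{x(p)}X'=T_{y(p)}X\subset\lie,\qquad c(W)=\dim(W\cap\tau^\perp)\quad\text{for a subspace }W\subset V.
$$
Since $C$ passes through very general points of $X$, generic smoothness gives
\begin{equation}\label{codim}
c(B^\perp)=\dim G/B-\dim X/B
\end{equation}
for every subgroup $B$.

We will use morphisms $\varphi\colon G'\to M$ of two kinds:
\begin{itemize}
\item[(a)] $M=\prod\PP^{r_j}$, and each component $\varphi_j$ is a surjective homomorphism $G'\to G_j$ followed by a standard embedding of $G_j$;
\item[(b)] $G'$ is an abelian variety, $M=G'$, and $\varphi$ is the identity.
\end{itemize}
Only countably many such maps will occur, so $C$ may be taken general with respect to all of them. Let $f\colon C\to M$ extend $\varphi\circ x$, and let $N$ be the normal bundle of $(f,t)$. In both cases $f^*T_M$ is nef, and $d\varphi$ extends to a map of bundles $\lie\otimes\Oc_C\to f^*T_M$.

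If $Q$ is a quotient bundle of $N$ and $p\in C$ is general, then $T_{f(p)}M\to Q_p$ is surjective. We regard $Q_p^\vee$ as a subspace of the cotangent space of $M$ at $f(p)$.

\begin{lemma}\label{quotient}
If $Q$ is a quotient bundle of $N$ with $\deg Q\le u$, then for general $p\in C$
$$
d\varphi^*(Q_p^\vee)\cap\tau^\perp\subset B(u)^\perp.
$$
\end{lemma}

\begin{proof}
Let $C$ be the fiber over $s\in S$. The map $(\varphi\circ x,t)\colon\Cc\dra M\times\PP^1$ is regular along $C$, because its indeterminacy locus has codimension at least two. Its differential induces a map $T_sS\otimes\Oc_C\to N$. Let $E\subset Q$ be the saturation of the image of
$$
(T_sS\otimes\Oc_C)\oplus t^*T_{\PP^1}\to N\to Q.
$$
The source is globally generated, so $\deg E\ge0$, and $Q_1=Q/E$ has degree $\le u$. Moreover $Q_1$ is a quotient of $f^*T_M$, so it is nef.

Let $Q_2\subset Q_1$ be the image of $\lie\otimes\Oc_C$. Then $\deg(Q_1/Q_2)\ge0$, and therefore $Q_2^\vee$ is a subbundle of $V\otimes\Oc_C$ of degree $\ge-u$. Its general fiber is $d\varphi^*(Q_{1,p}^\vee)$.

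As the family dominates $X'$, the fiber $E_p$ is the image of $d\varphi(\tau)\oplus T_{t(p)}\PP^1$. The second summand is redundant, since the tangent line to $C$ lies in this direct sum, maps onto $T_{t(p)}\PP^1$, and maps to zero in $N_p$. So $Q_{1,p}^\vee$ is the space of elements of $Q_p^\vee$ which vanish on $d\varphi(\tau)$, and
$$
Q_{2,p}^\vee=d\varphi^*(Q_p^\vee)\cap\tau^\perp.
$$
Thus $Q_2^\vee$ is conormal, and Proposition \ref{conormal}(3) applies.
\end{proof}

The degrees of $C$ in different quotients of $G'$ can have very different sizes. The next inequality accounts for all scales at once.

\begin{proposition}\label{master}
Let $\varphi$ be of kind \textup{(a)}, let $D=\dim M$, and suppose each $h_j=\deg(\varphi_j\circ x)$ is positive. For $s>0$, let $V(s)\subset V$ be spanned by the invariant forms pulled back from those $G_j$ with $h_j\le s$. Then
$$
\log k\ge\int_0^\infty\max\big\{0,\ c(V(s))-c(B(Ds)^\perp)\big\}\,\frac{ds}s-\log\big(3\,D!\,(2D)^D\big).
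$$
\end{proposition}

\begin{proof}
Put $D(s)=\sum_{h_j\le s}r_j$ and $\nu(s)=\#\{i\mid\mu_i\le s\}$. Then
$$
\log\frac{\prod\mu_i}{\prod h_j^{r_j}}=\int_0^\infty\big(D(s)-\nu(s)\big)\frac{ds}s,
$$
so by Corollary \ref{product} it is enough to bound $D(s)-\nu(s)$ from below.

Let $Q$ be the Harder--Narasimhan quotient of $N$ whose slopes are the $\mu_i\le s$. It has rank $\nu(s)$ and degree $\le Ds$. If $h_j>s$, then the pullback of $T_{\PP^{r_j}}$ has all slopes $>s$ and maps to zero in $Q$. Hence $Q_p^\vee$ lies in the sum of the cotangent spaces of the factors with $h_j\le s$. This sum has dimension $D(s)$, so $D(s)-\nu(s)\ge0$. It is mapped onto $V(s)$ by $d\varphi^*$, so $d\varphi^*(Q_p^\vee)$ has codimension at most $D(s)-\nu(s)$ in $V(s)$. Intersecting with $\tau^\perp$ and using Lemma \ref{quotient}, we find
$$
c(V(s))-\big(D(s)-\nu(s)\big)\le c(B(Ds)^\perp),
$$
as required.
\end{proof}

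\section{The degree of irrationality of homology covers}

This section contains the proofs of Theorems A and B. We keep the subvariety $X\subset G$, and let $X_n$ be a component of $[n]^{-1}(X)$. We begin with the upper bounds, which come from linear projections.

\begin{lemma}\label{upper}
Let $F\subset G$ be a closed subvariety of dimension $a\ge1$ whose image in $A$ has dimension $a_0$. Let $F_n$ be a component of $[n]^{-1}(F)$, of degree $\delta$ over $F$. Then
$$
\irr(F_n)\le\frac{\delta}{n^{a+a_0}}\,(L^a\cdot\overline F).
$$
\end{lemma}

\begin{proof}
General sections of $\La$ define a surjective morphism $\overline{F_n}\to\PP^{a_0}$. General sections of $L$ define a map to $\PP^{a-a_0}$ which is a finite morphism on the general fiber of the first map. Together they give a dominant rational map to $\PP^{a_0}\times\PP^{a-a_0}$ of degree
$$
\La^{a_0}L^{a-a_0}\cdot\overline{F_n}=\La^{a_0}\Lt^{a-a_0}\cdot\overline{F_n}=\frac\delta{n^{2a_0+(a-a_0)}}\ \La^{a_0}\Lt^{a-a_0}\cdot\overline F.
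$$
Here we used $\La^{a_0+1}\cdot\overline{F_n}=0$ and the projection formula. The last intersection number is at most $L^a\cdot\overline F$, because $\La$ and $\Lt$ are nef.
\end{proof}

The lower bounds in both theorems follow from one statement.

\begin{proposition}\label{lower}
For every $n\ge1$ and every covering family of degree $k$ on $X_n$, there is a subgroup $B_0\subset G$ such that the general member maps into a coset of $B_0$ and
$$
k\ge\kappa\,n^{e(X,B_0)}.
$$
\end{proposition}

\begin{proof}
We use the notation of \S2 with $G'=G$ and $\pi=[n]$, so that $y=nx$.

First we choose $B_0$. Define finite sets of subgroups $\Ac_0\subset\Ac_1\subset\cdots$ by
$$
\Ac_0=\Bc\cup\{T\},\qquad\Ac_{i+1}=\{(B_1\wedge B_2)+(B_3\wedge B_4)\mid B_1,\dots,B_4\in\Ac_i\}.
$$
Let $m_i$ be the least dimension of a group $B\in\Ac_i$ with $h_B(x)=0$. As $x$ is nonconstant, $g\ge m_0\ge\dots\ge m_g\ge1$, so $m_i=m_{i+1}$ for some $i<g$. Choose $B_0\in\Ac_i$ of dimension $m_i$ with $h_{B_0}(x)=0$. Since $C$ is very general, $h_{B_0}$ vanishes on the general member of the family. Put $T_0=T\wedge B_0$, and for $B\in\Bc$ put
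$$
B^\flat=B\wedge B_0,\qquad B^\sharp=B^\flat+T_0.
$$
These groups belong to $\Ac_{i+1}$ and are contained in $B_0$. Let $\Sc$ be the set of those which differ from $B_0$. Then $0\in\Sc$, and $h_B(x)>0$ for all $B\in\Sc$ because $m_{i+1}=\dim B_0$.

We apply Proposition \ref{master} to the maps $G\to G/B$ with $B\in\Sc$. All groups in sight belong to the finite set $\Ac_g$, which depends only on $X$. So $D\le K$, and the constants in Lemma \ref{hB}(2) are uniform. Put
$$
V^+(s)=B_0^\perp+V(s),\qquad\gamma(s)=c(V^+(s)),\qquad\gamma_0(s)=c(V^+(s)\cap T_0^\perp).
$$
Note that $V^+(s)=V(s)$ unless $V(s)=0$.

Fix $s>0$, and let $B=B(Ds)$ and $W=(B^\flat)^\perp=B^\perp+B_0^\perp$. The maximum appearing in Proposition \ref{master} is at least $\gamma(s)-c(W)$. Indeed, this is clear if $V(s)\ne0$, and otherwise $\gamma(s)-c(W)\le0$.

Since $h_{B_0}(y)=0$, Proposition \ref{conormal}(2) and Lemma \ref{hB}(2) give a constant $K_1\ge1$, depending only on $X$, with
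$$
h_{B^\flat}(y)\le K_1s,\qquad h_{B^\sharp}(y)\le K_1s.
$$
The image of $x$ in $G/B^\sharp$ lies in a translate of $B_0/B^\sharp$, which is an abelian variety. So Lemma \ref{hB}(1) gives $h_{B^\flat}(x)\le K_1s/n$ and $h_{B^\sharp}(x)\le K_1s/n^2$. Hence
$$
W\subset V^+(K_1s/n),\qquad W\cap T_0^\perp=(B^\sharp)^\perp\subset V^+(K_1s/n^2).
$$
For any subspace $W'\supset W$ we have $c(W')-c(W)\ge c(W'\cap T_0^\perp)-c(W\cap T_0^\perp)$. Taking $W'=V^+(K_1s/n)$, we conclude that
\begin{equation}\label{twosteps}
\gamma(s)-c(W)\ge\big[\gamma(s)-\gamma(K_1s/n)\big]+\big[\gamma_0(K_1s/n)-\gamma_0(K_1s/n^2)\big].
\end{equation}

It remains to integrate. If $\psi$ is a step function on $(0,\infty)$ with finitely many jumps, then for $r>0$
$$
\int_0^\infty\big(\psi(s)-\psi(s/r)\big)\frac{ds}s=\big(\psi(\infty)-\psi(0)\big)\log r.
$$
The function $\gamma$ increases from $c(B_0^\perp)$ to $c(V)$, and $\gamma_0$ increases from $c(B_0^\perp)$ to $c(T_0^\perp)$. So Proposition \ref{master} and \eqref{twosteps} yield
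$$
\log k\ge\big(c(V)+c(T_0^\perp)-2c(B_0^\perp)\big)\log n-K.
$$
By \eqref{codim} and the formula $b_1(B_0)=2\dim B_0-\dim T_0$, the coefficient of $\log n$ is $e(X,B_0)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\alpha\colon U\to G$ be the quasi-Albanese map (\cite{Iit}). Here $G$ is semiabelian, its abelian quotient is the Albanese variety of a smooth compactification of $U$, and $\alpha$ induces an isomorphism $H\cong H_1(G,\ZZ)$. There is nothing to prove if $G=0$. Otherwise the closure $X$ of $\alpha(U)$ has dimension $a\ge1$ and lies in no coset of a proper subgroup. The cover $U_n$ is the pullback of $[n]\colon G\to G$. It is irreducible and dominates $X_n=[n]^{-1}(X)$.

Choose a dominant generically finite map $U\dra X\times\PP^r$ over $X$. Its base change $U_n\dra X_n\times\PP^r$ has the same degree, so Lemma \ref{upper} gives
$$
\irr(U_n)\le K\irr(X_n)\le Kn^{b_1-a-a_0},
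$$
with constants depending on $U$.

Conversely, apply Proposition \ref{lower} to a connecting family on $X_n$ of minimal degree. Two general points of $X_n$ lie in the same coset of $B_0$, so $B_0=G$. Since $e(X,G)=b_1-a-a_0$, we get
$$
\irr(U_n)\ge\conn(U_n)\ge\conn(X_n)\ge\kappa\,n^{b_1-a-a_0}.
$$
\end{proof}

\begin{proof}[Proof of Theorem B]
In Proposition \ref{lower}, the map $X\to X/B_0$ contracts a covering family of curves, so $\dim X/B_0<\dim X$. Hence $\cov(X_n)\ge\kappa\,n^{e(X)}$.

For the upper bound, let $B$ be a subgroup attaining the minimum $e(X)$. Let $F_n$ be a component of a general fiber of $X_n\to X_n/B$. Its image $F$ under $[n]$ is a component of a general fiber of $X\to X/B$, so the degree of $\overline F$ is at most $K$. The dimension of $F$ is $\dim X-\dim X/B$. As $B/T_B\to A$ is finite, the image of $F$ in $A$ has dimension $\dim X/T_B-\dim X/B$. Finally, $F_n$ lies in a coset of $B$, so its degree over $F$ is at most $n^{b_1(B)}$. Lemma \ref{upper} now gives $\irr(F_n)\le Kn^{e(X)}$. The varieties $F_n$ sweep out $X_n$, and so $\cov(X_n)\le Kn^{e(X)}$.
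\end{proof}

\begin{remark}\label{covU}
If $\alpha$ is generically finite, then Remark \ref{basic} and Theorem B give $\cov(U_n)\asymp n^{e(X)}$ for $X=\overline{\alpha(U)}$. If it is not, then the fibers of $\alpha$ lift to $U_n$, and $\cov(U_n)$ is bounded.
\end{remark}

\begin{example}
For the Fano surface of a smooth cubic threefold, $\irr(U_n)\asymp n^6$. For the $d$th symmetric power of a curve of genus $g\ge d$ the order is $n^{2(g-d)}$, and for the moduli space $M_{0,m}$ it is $n^{(m-2)(m-3)/2}$. For a product of two curves of genera $2\le g_1\le g_2$, the degree of irrationality has order $n^{2g_1+2g_2-4}$, while the covering gonality has order $n^{2g_1-2}$.
\end{example}

\section{Covers of subvarieties of abelian varieties}

We turn to Theorem C, so now $G=A$ is an abelian variety with very ample class $L$. For a general isogeny $\pi\colon A'\to A$, the source need not have a projective embedding of small degree. Seshadri constants serve as a substitute.

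For an ample line bundle $L'$ on $A'$, let $\varepsilon(L')=\inf(L'\cdot Z)/\mult_0Z$, taken over irreducible curves $Z$ through $0$. If $\varepsilon<\varepsilon(L')$ and $m$ is large, then the sections of $L'^{\otimes m}$ generate all jets of order $\lfloor\varepsilon m\rfloor$ at any given point (\cite[Thm. 5.1.17]{PAG}). The following estimate uses the differentiation argument of Nakamaye (\cite{Nak}).

\begin{lemma}\label{seshadri}
We have $\varepsilon(\pi^*L)\ge\lambda(\pi)^2/g$.
\end{lemma}

\begin{proof}
Put $L'=\pi^*L$. Let $Z$ be an irreducible curve through $0$, and let $B'$ be the abelian subvariety it generates, of dimension $b$. Then
$$
L'^b\cdot B'\ge\deg(\pi|_{B'})\ge\lambda(\pi)^{2b}.
$$
So if $\eta<\lambda(\pi)^2$ and $r$ is large, a count of parameters gives a nonzero section $\sigma$ of $L'^{\otimes r}|_{B'}$ vanishing to order at least $\eta r$ at $0$. Let $Z_i$ be the sum of $i$ copies of $Z$, so that $Z_0=\{0\}$ and $Z_b=B'$. Let $m_i$ be the order of $\sigma$ at a general point of $Z_i$.

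For general $w\in Z_i$, the section $\sigma$ has generic order $m_{i+1}$ along $w+Z$. The cotangent bundle of $B'$ is trivial, so some derivative of $\sigma$ of order $m_{i+1}$ defines a nonzero section of $L'^{\otimes r}$ on $w+Z$. Locally on $B'$, this derivative vanishes at $w$ to order at least $m_i-m_{i+1}$. Hence
$$
(m_i-m_{i+1})\mult_0Z\le r\,(L'\cdot Z).
$$
Summing over $0\le i<b$ gives $\eta\mult_0Z\le b\,(L'\cdot Z)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem C]
For (1), take a covering family of degree $k$ on $X'$, and use the notation of \S2 with $\varphi$ of kind (b). Put $h=\deg y^*L$ and $r=e(X)/2$.

We first show that at least $r$ slopes of $N$ exceed $\kappa h$. Suppose $B\in\Bc$ satisfies $\dim X/B=\dim X$. Then $X\to A/B$ is quasi-finite on a dense open set, which meets the image of $y$, and Lemma \ref{height} gives $h\le Kh_B(y)$. By Proposition \ref{conormal}(2), there is therefore a constant $\kappa_1>0$ such that the group $B=B(g\kappa_1h)$ satisfies $\dim X/B<\dim X$.

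Let $Q$ be the Harder--Narasimhan quotient of $N$ whose slopes are the $\mu_i\le\kappa_1h$. Its degree is at most $g\kappa_1h$, so $Q_p^\vee\cap\tau^\perp\subset B^\perp$ by Lemma \ref{quotient}. Using \eqref{codim}, we obtain
$$
g-\operatorname{rank}Q\ge c(V)-c(B^\perp)=\tfrac12e(X,B)\ge r,
$$
as claimed.

Now put $\varepsilon=\lambda(\pi)^2/(2g)$, take $m$ large, and let $j=\lfloor\varepsilon m\rfloor$. By Lemma \ref{seshadri} there is a subspace $\Sigma\subset H^0(A',\pi^*L^{\otimes m})$ which maps isomorphically onto the $j$-jets at one point of $f(C)$, and hence at all but finitely many. Theorem \ref{count} gives
$$
\binom{j+g}g\le3k\,(j+1)^{g-r}\Big(1+\frac{2m}{\kappa_1}\Big)^r.
$$
Letting $m\to\infty$, we find
$$
k\ge\frac1{3\,g!}\Big(\frac{\kappa_1\varepsilon}2\Big)^r=\kappa\,\lambda(\pi)^{e(X)}.
$$

For (2), let $X\subset A$ be the Albanese image of $Y$. As $A$ is simple, $e(X)=2(q-d)$ and $\lambda(\pi)=(\deg\pi)^{1/(2q)}$ for every isogeny $\pi$. Divide the Galois group of $Y'\to Y$ by the image of the torsion of $H_1(Y,\ZZ)$. The resulting intermediate cover is the pullback of an isogeny $\pi$ of degree at least $\kappa\delta$, and it maps generically finitely onto $\pi^{-1}(X)$. The bound now follows from (1) and Remark \ref{basic}. By Theorem A, the covers $Y_n$, of degree $n^{2q}$, show that the exponent cannot be raised.
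\end{proof}

\section{Covers of subvarieties of tori}

Lastly we prove Theorem D. Let $G=T$ be a torus of dimension $g$, and let $X\subset T$ have dimension $d\ge1$ and lie in no coset of a proper subtorus. Let $\pi\colon T'\to T$ be an isogeny of degree $\delta$. We write the character lattices $\Xi\subset\Xi'$ of $T$ and $T'$ additively, and view them in $V$ by means of $d\log$. The index of $\Xi$ in $\Xi'$ is $\delta$. If $W\subset V$ is spanned by characters, then
\begin{equation}\label{rank}
c(W)=\dim W-\rho(W),
\end{equation}
where $\rho(W)$ is the transcendence degree of these characters as functions on $X'$.

The inequality $\irr(X')\le\mon(X')$ holds by definition. So, starting from a connecting family of degree $k$, we must find a monomial map of degree at most $Kk$. Its degree will be estimated as follows.

\begin{lemma}\label{bezout}
Let $e_1,\dots,e_g\in\Xi$ be a basis of $V$, and let $u_1,\dots,u_g>0$. Define a norm on $\Xi\otimes\RR$ by $\|\sum z_je_j\|=\max|z_j|u_j$. Let $P$ be the least value of $\prod_{j\in J}u_j$ over the sets $J$ for which $(e_j)_{j\in J}$ is a transcendence basis of the function field of $X$. If $\chi_1,\dots,\chi_d\in\Xi'$ define a dominant map $X'\to\Gm^d$, then its degree is at most
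$$
K\,\delta\,\|\chi_1\|\cdots\|\chi_d\|/P,
$$
where $K$ depends only on $X$ and the $e_j$.
\end{lemma}

\begin{proof}
Work on a smooth projective model of $X'$ on which all $\chi_i$ and $e_j$ are morphisms to $\PP^1$. Let $[\chi]$ denote the class of a fiber of $\chi$, which is nef. The degree in question is $[\chi_1]\cdots[\chi_d]$. Write $\chi_i=\sum z_{ij}e_j$ with rational $z_{ij}$, so that $|z_{ij}|\le\|\chi_i\|/u_j$. Comparing divisors of poles shows that $\sum_j|z_{ij}|[e_j]-[\chi_i]$ is an effective class. Since $[e_j]^2=0$, it follows that
$$
[\chi_1]\cdots[\chi_d]\le d!\,\|\chi_1\|\cdots\|\chi_d\|\sum_{|J|=d}\frac{\prod_{j\in J}[e_j]}{\prod_{j\in J}u_j}.
$$
The numerator is zero unless $(e_j)_{j\in J}$ is a transcendence basis. In that case it is at most $\delta$ times the degree of the corresponding map $X\to\Gm^d$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Take a connecting family of degree $k$ on $X'$, and use the notation of \S2. For $\chi\in\Xi'$ let $h(\chi)$ be the degree of $\chi\circ x\colon C\to\PP^1$. This function is subadditive, and $h(m\chi)=|m|h(\chi)$. The family is connecting and $X'$ lies in no coset of a proper subtorus, so $h(\chi)>0$ for all $\chi\ne0$. Hence $h_B(y)\ge1$ for all $B\ne T$, and Proposition \ref{conormal}(2) shows that $B(u)=T$ for small $u$.

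For each chain of groups in $\Bc$, fix once and for all a basis of $V$ consisting of elements of $\Xi$, such that $B^\perp$ is spanned by an initial segment for every $B$ in the chain. Let $e_1,\dots,e_g$ be the basis belonging to the chain $\{B(u)\}$, and put
$$
u_j=\inf\{s>0\mid e_j\in B(gs)^\perp\}.
$$
Then $0<u_1\le\dots\le u_g<\infty$. Apart from finitely many values of $s$, the space $B(gs)^\perp$ equals
$$
V_1(s)=\operatorname{span}\{e_j\mid u_j\le s\}.
$$
A character in $B^\perp$ factors through $T/B$, so Lemma \ref{height} and Proposition \ref{conormal}(2) give $h(e_j)\le Ku_j$. For the norm of Lemma \ref{bezout}, we deduce that $h(\chi)\le K_1\|\chi\|$ for all $\chi\in\Xi'$, with $K_1\ge1$ depending only on $X$.

In the coordinates given by the $e_j$, the lattice $\Xi'$ has covolume at most $1/\delta$, and the unit ball has volume $2^g/\prod u_j$. By Minkowski's second theorem there are linearly independent $\chi_1,\dots,\chi_g\in\Xi'$ whose norms $v_1\le\dots\le v_g$ satisfy
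\begin{equation}\label{minkowski}
v_1\cdots v_g\le u_1\cdots u_g/\delta.
\end{equation}
Apply Proposition \ref{master} to the maps $\chi_i\colon T'\to\Gm\subset\PP^1$, so that $D=g$. The space $V(s)$ contains
$$
V_2(s)=\operatorname{span}\{\chi_i\mid K_1v_i\le s\},
$$
and therefore
$$
\log k\ge\int_0^\infty\big(c(V_2(s))-c(V_1(s))\big)\frac{ds}s-K.
$$

Let $I$ be the set of $i$ for which $\chi_i$ is transcendental over the field generated by $\chi_1,\dots,\chi_{i-1}$ on $X'$. Define $J$ in the same way from the $e_j$. Both sets index transcendence bases. As $J$ is chosen greedily, $\prod_{j\in J}u_j=P$. By \eqref{rank},
$$
c(V_2(s))=\#\{i\notin I\mid K_1v_i\le s\},\qquad c(V_1(s))=\#\{j\notin J\mid u_j\le s\}.
$$
Evaluating the integral and using \eqref{minkowski}, we get
$$
k\ge\kappa\,\frac{\prod_{j\notin J}u_j}{\prod_{i\notin I}v_i}\ge\kappa\,\delta\,\frac{\prod_{i\in I}v_i}P.
$$
Only finitely many bases $(e_j)$ occur, so Lemma \ref{bezout} shows that the characters $(\chi_i)_{i\in I}$ define a map of degree at most $Kk$. Thus $\mon(X')\le K\conn(X')$.
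\end{proof}

\section{Open problems}

Our estimates identify orders of growth and make no attempt at good constants.

\begin{question}
Does $\irr(U_n)/n^{b_1-a-a_0}$ converge as $n\to\infty$? If so, is the limit computed by a rational fibration of the quasi-Albanese variety, at least when $U$ is a subvariety of it?
\end{question}

The exponent in Theorem C(2) is optimal, but an individual cover may have much larger covering gonality than the theorem predicts.

\begin{problem}
For a subvariety of general type of an abelian variety, determine $\cov(X')$ and $\irr(X')$ up to a bounded factor for every isogeny.
\end{problem}

Finally, characteristic zero entered through generic smoothness and through the semistability of symmetric powers. In characteristic $p$, Fermat surfaces of degree $p^r+1$ are unirational (\cite{Shi}), so Theorem A fails if inseparable maps are allowed in connecting families.

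\begin{question}
Do Theorems A and B hold in characteristic $p$, for $n$ prime to $p$, if one allows only separable maps and separable families of curves?
\end{question}

\end{document}
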